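# Torsion in the fundamental groups of line arrangements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finitely generated abelian group is the centre of the fundamental group of the complement of an arrangement of lines in $\mathbb{CP}^2$ defined over $\mathbb Q$. In particular, arrangement groups can have torsion. This answers a question of Falk and Randell. For an explicit arrangement of 168 lines, the group has an element of order two. We also obtain an obstruction to Aomoto's Riemann–Hilbert problem: some irreducible local systems with finite monodromy are not even subquotients of logarithmic systems with constant residues.

## 1. Introduction

An *arrangement group* is the fundamental group of the complement of finitely many hyperplanes in a complex affine or projective space. Falk and Randell asked [FR2, Problem 2.3]:

> Are all arrangement groups torsion-free?

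They also asked whether all arrangement groups are orderable. Marin [Ma] records as open the stronger question whether they are residually torsion-free nilpotent.

The previously known results on the groups themselves are positive. The group is torsion-free when the complement is aspherical, as for simplicial arrangements [De] and reflection arrangements [Be]. It is residually torsion-free nilpotent for fibre-type arrangements [FR1], for Coxeter arrangements and some other reflection arrangements [Ma], and for the families that embed in products of free groups [CFR, CF].

Torsion had been found in associated objects: in the homology of Milnor fibres [DS, Yo], and in lower central series quotients of degrees 4 and 5 [AGV]. Neither kind of torsion gives an element of finite order in the group. To my knowledge, no such element was known.

Write $\gamma_k$ for the lower central series and $\operatorname{gr}_k=\gamma_k/\gamma_{k+1}$.

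**Theorem A.** *Let $C$ be a finitely generated abelian group. There is an arrangement of lines in $\mathbb{CP}^2$, defined over $\mathbb Q$, whose group $\Pi$ has the following properties.*

1. *The centre $Z(\Pi)$ is isomorphic to $C$.*
2. *The quotient $\Pi/Z(\Pi)$ embeds in a finite direct product of free groups.*
3. *The centre lies in $\gamma_3\Pi$ and injects into $\operatorname{gr}_3\Pi\cong C\oplus\mathbb Z^r$. Here $r=\sum_P m_P(m_P-1)(m_P-2)/3$, summed over the intersection points $P$, where $m_P$ is the multiplicity of $P$.*

*For $C=\mathbb Z/2$ one can take 168 lines, with 72 points of multiplicity six and otherwise only double points.*

The corresponding central arrangement in $\mathbb C^3$ has group $\Pi\times\mathbb Z$.

**Corollary B.**

1. *Every finite abelian group embeds in an arrangement group. So arrangement groups need not be torsion-free, left-orderable, residually torsion-free nilpotent, or of finite cohomological dimension.*
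2. *Some arrangement group is not residually a finite $p$-group for any prime $p$.*
3. *The degree-three part of the holonomy Lie ring of an arrangement can have arbitrary finite torsion. There are arrangements that are decomposable over $\mathbb Q$ but not decomposable, in the sense of [PS, Su].*

The starting point of this work was the realization problem studied by Adachi and Hiroe [AH]. A local system on an affine arrangement complement is *Aomoto-realizable* if it is the monodromy of a flat connection
$$d-\sum_H A_H\,d\log f_H$$
with constant matrices $A_H$, where $f_H$ is an equation of the hyperplane $H$. Unipotent local systems are realizable [Ao, Ha], and [AH] produces further examples by middle convolution. In dimension one, every irreducible local system is realizable, by the theorem of Bolibrukh and Kostov [AB]. In dimension two, realizable local systems need not even detect the fundamental group.

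**Corollary C.** *For every nontrivial finite abelian group $C$ there is a line arrangement in $\mathbb C^2$ such that the elements of its group acting trivially on all Aomoto-realizable local systems form a subgroup isomorphic to $C$. Its complement carries an irreducible local system with finite nilpotent monodromy that is not a subquotient of any Aomoto-realizable local system.*

The groups in Theorem A are residually nilpotent, by (2) and (3), and hence residually finite. Whether all arrangement groups have these two properties is not decided here.

**The idea.** Four generic lines $a,b,c,d$ satisfy a cubic Orlik–Solomon relation. If a fifth line joins $a\cap b$ to $c\cap d$, this relation follows from quadratic ones. This is the mechanism behind Falk's theorem that parallel arrangements are quadratic [FR2, §2.1].

We take one line for each vertex of a 3-dimensional complex, and one such fifth line for each tetrahedron. The top cohomology of the complex then appears in $\operatorname{gr}_3$. For sparse complexes we show that it lifts to a central subgroup of the group itself. The commutator calculus is in the spirit of [CFR]. A non-orientable flat 3-manifold gives the 168 lines.

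Throughout, $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$.

## 2. Patterns

A *pattern* consists of two disjoint finite simple bipartite graphs $\Gamma_i=(V_i,E_i)$, with $V_i=V_i^+\sqcup V_i^-$ for $i=1,2$, together with a set $S\subseteq E_1\times E_2$ of *cells*. Put $V=V_1\cup V_2$ and $E=E_1\cup E_2$. We call $i$ the *side* of a vertex or edge of $\Gamma_i$. The letter $v$ denotes an edge in $E_1$, the letter $w$ an edge in $E_2$, and $u$ an edge on either side.

A cell $\tau=(v,w)$ has four vertices, one in each class $V_i^\pm$. We write $p\in\tau$ if $p$ is one of them. Thus the cells are the tetrahedra of a simplicial complex $\Sigma(S)$ with vertex set $V$. Let $S_u$ be the set of cells having $u$ as a coordinate. Define
$$
H(S)=\mathbb Z^S\big/\big\langle\, r(u,p): u\in E_i,\ p\in V_{3-i},\ i=1,2\,\big\rangle,
\qquad r(u,p)=\sum_{\tau\in S_u,\ p\in\tau}\tau .
$$
This group is $H^3(\Sigma(S);\mathbb Z)$, but we use only the displayed definition.

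Consider two conditions on a set of cells $S$.

* **(C1)** Two distinct edges $v,v'$ and two distinct edges $w,w'$ never give four cells $(v,w),(v,w'),(v',w),(v',w')$ of $S$.
* **(C2)** If each endpoint of $w$ is a vertex of some cell in $S_v$, then $(v,w)\in S$.

A pattern is *sparse* if $S$ is contained in a set $\widehat S\subseteq E_1\times E_2$ satisfying (C1) and (C2). It is *connected* if $\Sigma(S)$ is connected and every $S_u$ is nonempty.

Theorem A is the combination of the next two statements.

**Theorem 2.1.** *For each connected sparse pattern there is an arrangement of $|V|+|S|$ lines, defined over $\mathbb Q$, whose group satisfies (1)–(3) of Theorem A with $C=H(S)$. Its points of multiplicity at least three are indexed by $u\in E$ and have multiplicities $|S_u|+2$.*

**Proposition 2.2.** *Every finitely generated abelian group is $H(S)$ for some connected sparse pattern. For $\mathbb Z/2$ one can take $|V|=24$, $|E|=72$, $|S|=144$, and $|S_u|=4$ for all $u$.*

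Sections 3–5 prove Theorem 2.1, for a fixed connected sparse pattern. Section 6 proves Proposition 2.2.

## 3. The arrangement and its relations

### 3.1. The lines

Use coordinates $(s,t)$ on the plane. Left and right refer to $s$, and height refers to $t$.

Choose distinct rational numbers $m_p$ for $p\in V$, positive on $V_i^+$ and negative on $V_i^-$. Choose also rational numbers $n_p$. For distinct $p,q$ on the same side put
$$h_{pq}=-\frac{n_p-n_q}{m_p-m_q},$$
and write $h_u=h_{pq}$ if $u=pq$ is an edge. For a cell $\tau=(v,w)$, let $\ell_\tau^0$ be the line through $(0,h_v)$ and $(1,h_w)$. We require:

* **(G1)** On each side, the numbers $h_{pq}$ are pairwise distinct.
* **(G2)** No three lines $\ell^0_\tau$ meet at a point with $s\neq0,1$.
* **(G3)** $|h_v-h_{v'}|>2|h_w-h_{w'}|$ for all distinct $v,v'\in E_1$ and all $w,w'\in E_2$.

These conditions can be met. Condition (G1) holds for generic $n_p$. Three lines violating (G2) would have distinct first coordinates $v_j$ and distinct second coordinates $w_j$, and would satisfy
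$$\frac{h_{v_1}-h_{v_2}}{h_{v_1}-h_{v_3}}=\frac{h_{w_1}-h_{w_2}}{h_{w_1}-h_{w_3}}.$$
Three edges of a simple bipartite graph form a forest. Varying $n_p$ at a leaf of this forest changes exactly one $h_{v_j}$, so the equation fails generically. Finally, multiplying all $n_p$ with $p\in V_1$ by a large constant gives (G3) and preserves (G1) and (G2).

For a small rational $\varepsilon>0$, define the *vertex lines*
$$\ell_p:\quad s=i-1+\varepsilon(m_pt+n_p)\qquad(p\in V_i).$$
For an edge $u=pq\in E_i$, the point $P_u=\ell_p\cap\ell_q$ has coordinates $(i-1+O(\varepsilon),h_u)$. For $\tau=(v,w)$, let the *cell line* $\ell_\tau$ join $P_v$ to $P_w$. Let $\mathcal A$ consist of all vertex lines and cell lines.

**Lemma 3.1.** *For sufficiently small $\varepsilon$ the following hold.*

*(a) No line is vertical and no two lines are parallel. The points of multiplicity at least three are the $P_u$. The lines through $P_u$ are the $\ell_p$ with $p\in u$ and the $\ell_\tau$ with $\tau\in S_u$.*

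*(b) At $P_u$, the line of the positive endpoint of $u$ has the largest slope, and the line of the negative endpoint has the smallest.*

*(c) Let $p\notin u$ be on the same side as $u$. Then $\ell_p$ meets the lines $\ell_\tau$, $\tau\in S_u$, near $P_u$, either all to the left or all to the right of $P_u$.*

*(d) Let $(v,w)$ and $(v',w')$ be cells with $v\ne v'$ and $w\ne w'$. If $h_v-h_{v'}$ and $h_w-h_{w'}$ have opposite signs, their lines cross between the two multiple points on each line. Otherwise they cross to the right of $P_w$ and $P_{w'}$.*

*Proof.* As $\varepsilon\to0$, the line $\ell_\tau$ tends to $\ell^0_\tau$. The limiting slopes $h_w-h_v$ are distinct by (G1) and (G3), and $\ell_p$ has slope $1/(\varepsilon m_p)$. This gives (b) and the first sentence of (a).

In (d), put $\Delta=h_v-h_{v'}$ and $\Delta'=h_w-h_{w'}$. The limiting lines meet at $s=\Delta/(\Delta-\Delta')$. By (G3), this lies in $(2/3,1)$ if $\Delta\Delta'<0$ and in $(1,2)$ otherwise. This proves (d). At bounded height the vertex lines are close to $s=0$ or $s=1$, so by (G2) these crossings are double points. Two cell lines with a common coordinate $u$ meet at $P_u$.

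Two vertex lines $\ell_p,\ell_q$ on the same side meet at height $h_{pq}$. By (G1), the only other lines through that point are the cell lines having $pq$ as a coordinate. Two vertex lines on opposite sides meet at a point with $s$ bounded and $|t|\to\infty$, which lies on no third line. This proves (a).

Finally, in (c) the line $\ell_p$ misses $P_u$, passes within $O(\varepsilon)$ of it, and is steeper than every cell line. ∎

### 3.2. Randell's presentation

Let $G=\pi_1(\mathbb C^2\setminus\bigcup\mathcal A)$. We use Randell's presentation for a complexified real arrangement with no vertical line [Ra]; see also [OT, §5.3] and [CS].

The intersection points cut the real lines into segments and rays. There is one generator for each of these, called its *label*, and it is a meridian of its line. At an intersection point, let $g_1,\dots,g_m$ be the labels immediately to the left, from bottom to top. Let $g_j^+$ be the label immediately to the right on the line carrying $g_j$. The relations are
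$$
\zeta:=g_1\cdots g_m\ \text{ commutes with each } g_j,\qquad
g_j^+=(g_1\cdots g_{j-1})\,g_j\,(g_1\cdots g_{j-1})^{-1}. \tag{3.1}
$$
They imply
$$
g_j^+=(g_{j+1}\cdots g_m)^{-1}g_j\,(g_{j+1}\cdots g_m),\qquad g_m^+\cdots g_1^+=\zeta . \tag{3.2}
$$
In particular, the two outermost labels do not change. At a double point, the two labels commute and neither changes.

By Lemma 3.1(b), a vertex line $\ell_p$ has a single label $x_p$. The label of a cell line $\ell_\tau$, $\tau=(v,w)$, can change only at $P_v$ and $P_w$. Let $y_\tau$ be its label between these two points.

The *generators at $u$* are the $x_p$ with $p\in u$ and the $y_\tau$ with $\tau\in S_u$. They are the right labels at $P_u$ if $u\in E_1$, and the left labels if $u\in E_2$. Let $G_u$ be the subgroup they generate. It is generated by the left labels at $P_u$, and also by the right labels. Put
$$L_u=[G_u,G_u],$$
and let $\zeta_u$ be the central element of $G_u$ given by (3.1).

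Any one label at $P_u$ is a word in $\zeta_u$ and the other labels on the same side of $P_u$. This gives a fact that we use repeatedly.

**(F)** *All but at most one of the left labels at $P_u$ generate a subgroup whose commutator subgroup is $L_u$. The same holds for the right labels. So an element commuting with all but at most one of the generators at $u$ commutes with $L_u$.*

**Proposition 3.2.** *The elements $x_p$ and $y_\tau$ generate $G$ and satisfy the following relations.*

* **(R1)** $[x_p,x_q]=1$ *unless $pq\in E$.*
* **(R2)** $[x_p,y_\tau]=1$ *unless $p\in\tau$.*
* **(R3)** $[y_\tau,y_\sigma]=1$ *unless $\tau$ and $\sigma$ have a common coordinate.*
* **(R4)** *For $u=pq$, the central element of $G_u$ has the form $\zeta_u=x_qx_p\,y_1\cdots y_k$, for a suitable order of $p,q$ and a suitable order $y_1,\dots,y_k$ of the $y_\tau$ with $\tau\in S_u$.*

*Proof.* Generation and (R1) are immediate. For (R4), cyclically permute the factors of $\zeta_u$.

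For (R2), let $u$ be the coordinate of $\tau$ on the side of $p$, so that $p\notin u$. By Lemma 3.1(c), $x_p$ commutes with all left labels or with all right labels of the cell lines at $P_u$. By (R1), it also commutes with $x_q$, where $q$ is the endpoint of $u$ with the same sign as $p$. Hence it commutes with $L_u$, by (F). The left and right labels of a line differ by an element of $L_u$. So $x_p$ commutes with $y_\tau$.

For (R3), fix $w,w'\in E_2$ with $h_w<h_{w'}$. List the generators $y_\tau$ with $\tau\in S_w$ as $y_1,\dots,y_k$, so that the heights $\alpha_1<\dots<\alpha_k$ of their first coordinates increase. Define $y'_1,\dots,y'_l$ and $\beta_1<\dots<\beta_l$ in the same way for $w'$. We must show that $[y_i,y_j']=1$ when $\alpha_i\neq\beta_j$.

If $\alpha_i>\beta_j$, this follows directly from Lemma 3.1(d). If $\alpha_i<\beta_j$, that lemma says that the right labels $y_i^+$ and $y_j'^+$ commute. Put
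$$\hat y_i=(y_1\cdots y_{i-1})y_i(y_1\cdots y_{i-1})^{-1},\qquad
\check y_i=(y_{i+1}\cdots y_k)^{-1}y_i(y_{i+1}\cdots y_k),$$
and define $\hat y'_j,\check y'_j$ similarly. Let $X_\pm=\prod_{p\in V_2^\pm}x_p$. The left labels at $P_w$ are $x_c,y_1,\dots,y_k,x_d$, where $c$ and $d$ are the positive and negative endpoints of $w$. So (3.1), (3.2), (R1) and (R2) give
$$y_i^+=X_+\hat y_iX_+^{-1}=X_-^{-1}\check y_iX_- .$$
The same formulas hold at $w'$, with the same $X_\pm$. Therefore
$$[\hat y_i,\hat y_j']=[\check y_i,\check y_j']=1\qquad\text{if }\alpha_i<\beta_j. \tag{3.3}$$

By (C1), the two lists of heights have at most one common value $\eta$. If they have none, put $\eta=+\infty$.

If $\alpha_i<\eta$, then $y_i$ commutes with every $y_j'$, by induction on $i$. Indeed, $y_1,\dots,y_{i-1}$ commute with every $y'_j$. So (3.3) shows that $y_i$ commutes with $\hat y_j'$ when $\beta_j>\alpha_i$. It also commutes with $y_j'$ when $\beta_j<\alpha_i$. These elements together generate $\langle y_1',\dots,y_l'\rangle$.

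Similarly, if $\beta_j>\eta$, then $y_j'$ commutes with every $y_i$, by descending induction on $j$. Indeed, it commutes with $\check y_i$ when $\alpha_i<\beta_j$ and with $y_i$ when $\alpha_i>\beta_j$.

The remaining pairs have $\alpha_i\ge\eta\ge\beta_j$. If $\alpha_i\ne\beta_j$, then $\alpha_i>\beta_j$, a case already treated. ∎

## 4. A central subgroup

This section uses only (R1)–(R4), (F) and sparseness. The relations and (C1) are symmetric in the two sides. Condition (C2) is used only in Lemma 4.2, whose conclusion is symmetric.

**Lemma 4.1.** *Let $u\in E_i$. Then $L_u$ commutes with*

*(a) $x_p$, for $p\in V_i$ with $p\notin u$;*

*(b) $y_\tau$, for $\tau\notin S_u$;*

*(c) $L_{u'}$, for $u'\in E_i$ with $u'\ne u$.*

*Proof.* (a) Since $\Gamma_i$ is bipartite, $p$ is adjacent to at most one endpoint of $u$. Apply (R1), (R2) and (F).

(b) Let $u'\neq u$ be the coordinate of $\tau$ on side $i$. At most two generators at $u$ can fail to commute with $y_\tau$. One is $x_p$, if $u$ and $u'$ have a common endpoint $p$. The other is $y_\sigma$, if some $\sigma\in S_u$ has the same coordinate as $\tau$ on the other side; call $\sigma$ the *partner* of $\tau$. If at most one of these two generators exists, (F) applies. Call this the easy case.

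Suppose that both exist. Let $B$ be the set of generators at $u$ other than $x_p$ and $y_\sigma$. Every $g\in B$ commutes with $y_\tau$. It also commutes with $L_{u'}$. For the remaining $x$-generator this is (a). For $g=y_\rho$, condition (C1) says that $\rho$ has no partner in $S_{u'}$, so the easy case applies with $u$ and $u'$ interchanged.

Since $x_p\in G_{u'}$, all conjugates of $y_\tau$ by powers of $x_p$ lie in $y_\tau L_{u'}$. They therefore commute with $B$. Equivalently, $y_\tau$ commutes with all conjugates of elements of $B$ by powers of $x_p$. These conjugates generate a normal subgroup of $\langle B,x_p\rangle$ with cyclic quotient. By (F), that subgroup contains $L_u$.

(c) By (a) and (b), $L_u$ commutes with all generators at $u'$, except possibly that of a common endpoint of $u$ and $u'$. Apply (F). ∎

Put $\mathcal L_i=\langle L_u:u\in E_i\rangle$. Each generator $y_\tau$, and each $x_p$ with $p\in V_i$, either lies in $G_u$ or commutes with $L_u$. Together with (R2), this gives:

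**(N)** *For $u\in E_i$, the group $L_u$ is normalized by all $y_\tau$ and by all $x_p$ with $p\in V_i$. Hence so is $\mathcal L_i$. For $\tau\in S_u$, conjugation by these $x_p$ preserves the coset $y_\tau L_u$.*

**Lemma 4.2.** *The groups $\mathcal L_1$ and $\mathcal L_2$ commute.*

*Proof.* We show that $[L_v,L_w]=1$ for all $v\in E_1$ and $w\in E_2$.

First suppose that $(v,w)\notin\widehat S$. By (C2), some endpoint $d$ of $w$ lies in no cell of $S_v$. Then $x_d$ commutes with $G_v$, by (R1) and (R2). Every $y_\tau$ with $\tau\in S_w$ commutes with $L_v$, by Lemma 4.1(b). Now apply (F) at $w$.

Next suppose that $(v,w)\in\widehat S$. Write $X_u=\langle x_p:p\in u\rangle$. The groups $X_v$ and $X_w$ commute. Define
$$
\begin{aligned}
N_v&=\big\langle [X_v,X_v],\ y_{(v,w')}^{\,g} : (v,w')\in S,\ w'\neq w,\ g\in X_v\big\rangle,\\
N_w&=\big\langle [X_w,X_w],\ y_{(v',w)}^{\,h} : (v',w)\in S,\ v'\neq v,\ h\in X_w\big\rangle .
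\end{aligned}
$$
The group $N_v$ is normal, with abelian quotient, in the group generated by $X_v$ and the listed $y_{(v,w')}$. So $L_v\subseteq N_v$ by (F), and likewise $L_w\subseteq N_w$. It suffices to show that $N_v$ and $N_w$ commute.

The group $[X_v,X_v]\subseteq L_v$ commutes with $X_w$, and with each $y_{(v',w)}$ by Lemma 4.1(b). So it commutes with $N_w$. Symmetrically, $[X_w,X_w]$ commutes with $N_v$.

It remains to consider $y_{(v,w')}^g$ and $y_{(v',w)}^h$. Conjugating both by $(gh)^{-1}$ and using (N), we obtain elements of
$$y_{(v,w')}L_{w'}\qquad\text{and}\qquad y_{(v',w)}L_{v'} .$$
The two displayed $y$'s commute by (R3). Each commutes with the group in the other coset, by Lemma 4.1(b). Finally, $(v',w')\notin\widehat S$ by (C1), so $L_{v'}$ and $L_{w'}$ commute by the first case. ∎

Let $\tau=(v,w)$ be a cell, and let $a\in v$ and $c\in w$ be any endpoints. Put
$$\lambda=[y_\tau,x_a]\in L_v,\qquad \mu=[y_\tau,x_c]\in L_w .$$
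Then
$$y_\tau^{x_ax_c}=y_\tau\,\mu\,\lambda\,[\lambda,x_c],\qquad
y_\tau^{x_cx_a}=y_\tau\,\lambda\,\mu\,[\mu,x_a].$$
Now $x_a$ commutes with $x_c$, and $\lambda$ commutes with $\mu$ by Lemma 4.2. We may therefore define
$$z_\tau(a,c):=[\lambda,x_c]=[\mu,x_a]. \tag{4.1}$$

**Lemma 4.3.** *Each $z_\tau(a,c)$ is central in $G$. Moreover,*
$$\prod_{\tau\in S_v,\ c\in\tau}z_\tau(a,c)=1\quad(a\in v,\ c\in V_2),\qquad
\prod_{\tau\in S_w,\ a\in\tau}z_\tau(a,c)=1\quad(c\in w,\ a\in V_1). \tag{4.2}$$

*Proof.* *Step 1. The element $z=z_\tau(a,c)$ commutes with $x_p$ for $p\notin\tau$, with $y_\sigma$ for $\sigma\ne\tau$, and with $\mathcal L_1$, $\mathcal L_2$, $\zeta_v$ and $\zeta_w$.*

Suppose that $g$ commutes with $\lambda$ and that $x_cgx_c^{-1}\in g\mathcal L_2$. By Lemma 4.2, $x_cgx_c^{-1}$ also commutes with $\lambda$. So $g$ commutes with $\lambda^{x_c}$, and hence with $z=\lambda^{-1}\lambda^{x_c}$.

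By Lemmas 4.1 and 4.2 and (N), this applies to $x_p$ for $p\in V_1$ with $p\notin v$, to $y_\sigma$ for $\sigma\notin S_v$, and to every element of $\mathcal L_2$. It also applies to $\zeta_v$, by (R4) and (N). The symmetric argument, using $z=[\mu,x_a]$, gives the remaining assertions. Note that every $\sigma\neq\tau$ lies outside $S_v$ or outside $S_w$.

*Step 2. The relations (4.2) hold, for a suitable order of the factors.*

Fix $v$, an endpoint $a\in v$, and $c\in V_2$. Order the generators $y_j=y_{\tau_j}$ at $v$ as in (R4). Then $y_1\cdots y_k\in X_v\zeta_v$. Hence
$$\kappa=[y_1\cdots y_k,x_a]$$
lies in $X_v$, and so commutes with $x_c$.

Put $\lambda_j=[y_j,x_a]$ and $t_j=y_{j+1}\cdots y_k$. Expanding the commutator gives $\kappa=\lambda_1^{t_1}\cdots\lambda_k^{t_k}$. Put $z_j=[\lambda_j,x_c]$. This is $z_{\tau_j}(a,c)$ if $c\in\tau_j$, and is $1$ otherwise. By (N), $t_j^{x_c}=t_jf_j$ for some $f_j\in\mathcal L_2$. By Step 1 and Lemma 4.2,
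$$(\lambda_j^{t_j})^{x_c}=(\lambda_jz_j)^{t_jf_j}=\lambda_j^{t_j}z_j .$$
The $z_j$ commute with $L_v$. Thus $\kappa=\kappa^{x_c}=\kappa\,z_1\cdots z_k$, which proves the first relation. The second is symmetric.

*Step 3. Centrality.*

Let $\tau=(v,w)$ with $v=ab$ and $w=cd$. By Step 2, $z=z_\tau(a,c)$ is a word in the elements $z_\sigma(a,c)$ with $\sigma=(v,w')$, $w'\neq w$ and $c\in w'$. Since $\Gamma_2$ is simple, $d\notin w'$. By Step 1, these elements commute with $x_d$ and with $y_\tau$. Hence so does $z$.

Now $z$ commutes with $\zeta_w$ and with every generator at $w$ other than $x_c$. It therefore commutes with $x_c$ as well. Symmetrically, it commutes with $x_b$ and $x_a$. Thus $z$ commutes with all generators of $G$. ∎

Let $K$ be the central subgroup generated by all the $z_\tau(a,c)$. Write $z_\tau$ for $z_\tau(a,c)$ when both $a$ and $c$ are positive.

**Lemma 4.4.** *The assignment $\tau\mapsto z_\tau$ defines a surjection $H(S)\to K$. Moreover, $[G,G]=K\mathcal L_1\mathcal L_2$.*

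*Proof.* Fix $v=ab$ and $c\in V_2$. For $\lambda\in L_v$, put $\varphi(\lambda)=[\lambda,x_c]$. We first show that $\varphi$ is a homomorphism $L_v\to K$ that is invariant under conjugation by $G_v$.

Let $D$ be the centralizer of $\mathcal L_1$ in $G$. It contains $\mathcal L_2$ and is normalized by $G_v$. By (N), $g^{x_c}\in gD$ for each generator $g$ at $v$, and hence for all $g\in G_v$.

Since $K$ is central, $L^0=\{\lambda\in L_v:\varphi(\lambda)\in K\}$ is a subgroup on which $\varphi$ is a homomorphism. For $\lambda\in L^0$ and $g\in G_v$ we have
$$(\lambda^g)^{x_c}=(\lambda\,\varphi(\lambda))^{g^{x_c}}=\lambda^g\varphi(\lambda).$$
So $L^0$ is normal in $G_v$, and $\varphi$ is invariant on it.

It remains to check that $L^0$ contains the commutators of the generators at $v$. We have $\varphi([x_a,x_b])=1$. The elements $\varphi([y_\tau,x_a])$ and $\varphi([y_\tau,x_b])$ are generators of $K$ or are trivial. Finally, let $\tau=(v,w)$ and $\sigma=(v,w')$ be distinct cells. By (N),
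$$[y_\tau,y_\sigma]^{x_c}=[y_\tau f,\,y_\sigma f']\qquad\text{with } f\in L_w,\ f'\in L_{w'}.$$
By Lemmas 4.1 and 4.2, $f$ commutes with $y_\sigma$, $f'$ and $L_v$, and $f'$ commutes with $y_\tau$ and $L_v$. So this commutator equals $[y_\tau,y_\sigma]$, and $\varphi([y_\tau,y_\sigma])=1$. Hence $L^0=L_v$.

It follows that $g\mapsto\varphi([y_\tau,g])$ is a homomorphism on $G_v$ for each $\tau\in S_v$. For $c\in\tau$, evaluating it at $\zeta_v$ gives $z_\tau(a,c)\,z_\tau(b,c)=1$. Symmetrically, changing the endpoint $c$ also inverts $z_\tau(a,c)$. Thus the $z_\tau$ generate $K$, and (4.2) says that they satisfy the defining relations of $H(S)$.

We have also shown that $[L_u,x_p]\subseteq K$ when $u$ and $p$ are on opposite sides. Together with (N), this shows that $K\mathcal L_1\mathcal L_2$ is normal in $G$. It lies in $[G,G]$, and the quotient by it is abelian by (R1)–(R3). ∎

## 5. Proof of Theorem 2.1

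### 5.1. The central subgroup survives in degree three

Let $\mathfrak h$ be the holonomy Lie ring of $\mathcal A$. It is generated over $\mathbb Z$ by elements $e_\ell$, $\ell\in\mathcal A$, of degree one, subject to
$$\Big[\sum_{\ell'\ni P}e_{\ell'},\ e_\ell\Big]=0\qquad(P\in\ell\text{ an intersection point}). \tag{5.1}$$

We recall why $\operatorname{gr}_3G\cong\mathfrak h_3$; compare [PoS]. Use (3.1) to eliminate all labels except the leftmost label of each line. This gives $G=F/R$, with $F$ free on $\mathcal A$, and with the relators $[g_1\cdots g_m,g_j]$, $j<m$, at each intersection point.

The classes of these relators in $\operatorname{gr}_2F=\Lambda^2\mathbb Z^{\mathcal A}$ are left-hand sides of (5.1), and they span all of those. They are linearly independent, because different points involve disjoint sets of pairs of lines. Since the relators generate $R/[R,F]$, it follows that $R\cap\gamma_3F=[R,F]$. Hence
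$$\operatorname{gr}_3G=\gamma_3F\big/[R,F]\,\gamma_4F=\mathfrak h_3 .$$

**Lemma 5.1.** *There is a homomorphism $\operatorname{gr}_3G\to H(S)$ sending the class of $z_\tau$ to $\tau$.*

*Proof.* We construct a graded Lie ring concentrated in degrees one, two and three.

* Degree one is free abelian on symbols $\xi_p$ for $p\in V$ and $\eta_\tau$ for $\tau\in S$.
* Degree two is free abelian on symbols $U_\tau^1$ and $U_\tau^2$ for $\tau\in S$.
* Degree three is $H(S)$.

Let $\epsilon_p(\tau)$ be the sign of $p$ if $p\in\tau$, and $0$ otherwise. For $p\in V_i$, set
$$[\eta_\tau,\xi_p]=\epsilon_p(\tau)\,U_\tau^i,\qquad [U_\tau^{3-i},\xi_p]=\epsilon_p(\tau)\,\tau .$$
For an edge $u=pq\in E_i$ with $p$ positive, set
$$[\xi_p,\xi_q]=\sum_{\tau\in S_u}U^i_\tau .$$
Extend by antisymmetry, and let all other brackets of generators be zero.

The Jacobi identity needs checking only on triples of distinct generators of degree one. If at least two of them are $\eta$'s, every term vanishes. For $\eta_\tau,\xi_p,\xi_q$, it reduces to
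$$[[\eta_\tau,\xi_p],\xi_q]=[[\eta_\tau,\xi_q],\xi_p].$$
Both sides vanish if $p$ and $q$ are on the same side, and both equal $\epsilon_p(\tau)\epsilon_q(\tau)\,\tau$ otherwise. For three $\xi$'s, each term is either zero or of the form $\pm r(u,p)$, which is zero in $H(S)$.

The assignment $e_{\ell_p}\mapsto\xi_p$, $e_{\ell_\tau}\mapsto\eta_\tau$ respects (5.1). At double points this is clear. At $P_u$ it follows from the displayed brackets, because the two endpoints of $u$ have opposite signs. We obtain a map $\mathfrak h_3\to H(S)$. It sends the class of $z_\tau=[[y_\tau,x_a],x_c]$ to $[[\eta_\tau,\xi_a],\xi_c]=\tau$. ∎

By Lemmas 4.4 and 5.1, the composite $H(S)\to K\to\operatorname{gr}_3G\to H(S)$ is the identity, and its first map is surjective. Therefore
$$K\cong H(S),\qquad\text{and }K\text{ injects into }\operatorname{gr}_3G. \tag{5.2}$$

### 5.2. The quotient and the centre

Set equal to $1$ the labels of all lines that miss $P_u$. The presentation (3.1) becomes
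$$\langle g_1,\dots,g_m\mid g_1\cdots g_m\text{ is central}\rangle,\qquad m=|S_u|+2 .$$
So $G_u$ has this presentation, and we obtain a retraction $\rho_u:G\to G_u$. The group $F_u=G_u/\langle\zeta_u\rangle$ is free of rank $m-1\ge2$, and $G_u\cong F_u\times\mathbb Z$.

Two distinct points lie on at most one common line, so $\rho_u$ kills $L_{u'}$ for $u'\ne u$. By (4.1), $z_\tau$ lies in the normal closures of both $L_v$ and $L_w$. So every $\rho_u$ kills $K$.

By Lemmas 4.1, 4.2 and 4.4, each $g\in[G,G]$ can be written as
$$g=k\prod_{u\in E}l_u,\qquad k\in K,\quad l_u\in L_u, \tag{5.3}$$
and then $\rho_u(g)=l_u$. Consequently, $K$ is exactly the set of elements of $[G,G]$ that are killed by all the $\rho_u$.

The map $\operatorname{gr}_3G\to\bigoplus_u\operatorname{gr}_3G_u$ is surjective, because $\rho_u$ is the identity on $\gamma_3G_u$ and the other retractions kill this subgroup. By (5.3), its kernel is the image of $K$. The group $\operatorname{gr}_3G_u$ is free abelian of rank $m(m-1)(m-2)/3$. With (5.2), this gives
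$$\operatorname{gr}_3G\cong H(S)\oplus\mathbb Z^r .$$

Now pass to $\mathbb{CP}^2$. Let $\delta$ be the product of the leftmost labels of all lines, from bottom to top. It is a loop around the line at infinity, so the projective arrangement group is $\Pi=G/\langle\!\langle\delta\rangle\!\rangle$. No two lines are parallel, so the braid monodromy at infinity is the full twist, and $\delta$ is central. Its class in $G^{\mathrm{ab}}=\mathbb Z^{\mathcal A}$ is $(1,\dots,1)$. Hence $G\cong\Pi\times\mathbb Z$, and $K$ embeds in $\Pi$.

Since $\rho_u(\delta)=\zeta_u$, the retractions induce a homomorphism
$$\rho:\Pi\longrightarrow\prod_{u\in E}F_u,$$
which is surjective onto each factor.

Suppose that $g\in G$ represents an element of $\ker\rho$. Then the coordinates of its class in $\mathbb Z^{\mathcal A}$ agree on all lines through any given $P_u$. The pattern is connected, so all these coordinates are equal. After multiplying by a power of $\delta$, we may assume that $g\in[G,G]$. Then $\rho_u(g)\in L_u\cap\langle\zeta_u\rangle=1$ for all $u$, and so $g\in K$. Thus $\ker\rho=K$.

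Each $F_u$ has trivial centre, so $Z(\Pi)\subseteq\ker\rho=K$. The reverse inclusion is Lemma 4.3. This proves Theorem 2.1. ∎

## 6. Construction of patterns

### 6.1. The cubic lattice

We start from an infinite pattern. Let $\Gamma_1$ be the unit grid on $\mathbb Z^3$, and let $\Gamma_2$ be its translate by $(\frac12,\frac12,\frac12)$. Colour each grid by parity.

Each edge of either grid passes through the centre of a unit square of the other grid, called its *dual square*. Declare $(v,w)$ to be a cell if $w$ is one of the four edges of the dual square of $v$. This holds exactly when the midpoints of $v$ and $w$ are at distance $\frac12$, so the condition is symmetric. (These cells are the chambers of the Coxeter complex of type $\widetilde A_3$.)

Order the vertices of a cell $\tau$ by their classes $V_1^+,V_1^-,V_2^+,V_2^-$, and let $o(\tau)=\pm1$ be the orientation of the resulting simplex in $\mathbb R^3$. Each nonzero relation $r(u,p)$ has two terms, given by the two edges of the dual square of $u$ at its corner $p$. These two tetrahedra lie on opposite sides of their common face, so they have opposite values of $o$.

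The *incidence graph* of a pattern has vertex set $E$, and its edges are the cells. Here it is connected, because any two edges of the cubic grid are joined by a chain of unit squares.

**Lemma 6.1.** *Let $\Lambda$ be a cocompact group of isometries of $\mathbb R^3$ preserving each of the four vertex classes. Suppose that every nontrivial element of $\Lambda$ moves every vertex by at least $4$ in the $\ell^1$ norm. Then the quotient by $\Lambda$ is a connected pattern satisfying (C1) and (C2). Its group $H(S)$ is $\mathbb Z$ if $\Lambda$ preserves orientation, and is $\mathbb Z/2$ otherwise.*

*Proof.* Any set of vertices of $\ell^1$-diameter at most $3$ injects into the quotient. So the quotient graphs are simple, and each dual square maps to an embedded 4-cycle. A 4-cycle in a simple bipartite graph has no chord, which gives (C2).

The union of two distinct unit squares with a common edge has diameter $3$. So their images have no second common edge, which gives (C1). Connectedness is clear.

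The relations in the quotient are the images of the two-term relations above. They link the four cells at each $u$ cyclically, and the incidence graph is connected. So there is an element $e\in H(S)$ with $\tau=o(\tilde\tau)\,e$ for every cell $\tau$ and every lift $\tilde\tau$ of it.

If $\Lambda$ preserves orientation, then $o$ descends to the quotient and defines an isomorphism $H(S)\to\mathbb Z$. Otherwise $e=-e$, and sending every cell to $1$ defines an isomorphism $H(S)\to\mathbb Z/2$. ∎

### 6.2. The 168 lines

Let $\Lambda_0\subset\mathbb Z^3$ be the lattice spanned by
$$(2,-2,0),\qquad(1,-1,2),\qquad(3,3,2).$$
It has index $24$. Define
$$g(t_1,t_2,t_3)=(t_2+2,\ t_1+1,\ t_3+1).$$
This map reverses orientation and normalizes $\Lambda_0$, and $g^2$ is translation by $(3,3,2)$. Let $\Lambda=\Lambda_0\cup\Lambda_0g$. Every element of $\Lambda$ preserves both grids and changes the coordinate sum by an even integer. So $\Lambda$ preserves the four vertex classes.

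We check the displacement condition. Let $\nu=i(2,-2,0)+j(1,-1,2)+k(3,3,2)$.

* If $k\neq0$, then $\|\nu\|_1\ge|\nu_1+\nu_2|=6|k|\ge6$.
* If $k=0$ and $\nu\ne0$, then $\|\nu\|_1=2|2i+j|+2|j|\ge4$.
* For the map $t\mapsto g(t)+\nu$, the displacement $d$ of any point has $d_1+d_2=3+6k$, and $d_3$ is odd. So $\|d\|_1\ge4$.

Lemma 6.1 gives $H(S)=\mathbb Z/2$. Each quotient graph has $12$ vertices and $36$ edges. Every edge lies in four cells, so there are $144$ cells. The resulting arrangement has $24+144=168$ lines and $72$ points of multiplicity six.

### 6.3. Arbitrary abelian groups

Write $C=\bigoplus_{j=1}^k\mathbb Z/d_j$, with $k\ge1$ and all $d_j\ge0$. Let $T_1,\dots,T_k$ be disjoint copies of the quotient of the lattice pattern by $n\mathbb Z^3$, where $n$ is large and even. In $T_j$, mark $d_j+1$ cells with $o=+1$, at pairwise distance at least $6$. Here distance is measured in the 1-skeleton of the simplicial complex.

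We make two kinds of identification, each matching the vertices and edges of the marked cells according to their classes.

* If $d_j\ge1$, identify the first $d_j$ marked cells of $T_j$ to a single cell $\sigma_j$.
* Identify the last marked cells of all the $T_j$ to a single cell $\sigma_0$.

Call the resulting set of cells $\widehat S$. Let $S$ be obtained by deleting the cells $\sigma_j$ with $j\ge1$. This pattern is connected.

**Sparseness.** A double edge, or a violation of (C1) or (C2) in $\widehat S$, involves a set of vertices of diameter at most $2$. If that set contains no glued vertex, the violation occurs in a single $T_j$, which is impossible.

Otherwise it occurs within distance $2$ of one glued cell $\sigma=(v_0,w_0)$. The full subpattern on that neighbourhood is a union of pieces, any two of which meet exactly in $\sigma$ with its edges and vertices. Each piece is a full subpattern of some $T_j$, so it is simple and satisfies (C1) and (C2). We check these properties for the union.

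Its graphs are simple, because the only edges between shared vertices are $v_0$ and $w_0$.

A violation of (C1) is a 4-cycle in the incidence graph. Its vertices other than $v_0$ and $w_0$ span a connected path, since $v_0$ and $w_0$ would be adjacent on the cycle if both occurred. Hence the cycle lies in one piece, which is impossible.

For (C2), suppose that each endpoint of $w$ lies in a cell of $\widehat S_v$. If $v$ and $w$ lie in no common piece, then both endpoints of $w$ are shared. This forces $w=w_0$, a contradiction. So they lie in a common piece. If an endpoint of $w$ lies in a cell of $\widehat S_v$ from another piece, then $v=v_0$ and that endpoint is shared, so it also lies in $\sigma$. Thus (C2) in the common piece gives $(v,w)\in\widehat S$.

**The group.** The unmarked cells of $T_j$ remain linked by relations that involve no marked cell. Indeed, at each edge $u$ at most one of the four cells is marked, and the other three remain linked. Also, the incidence graph stays connected when the marked cells are removed. To see this, let $(v,w)$ be marked, with $a\in v$ and $c\in w$. The six cells containing both $a$ and $c$ form a hexagon in the incidence graph, and only one of them is marked.

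So each unmarked cell $\tau$ of $T_j$ equals $o(\tau)e_j$ for a single element $e_j$, and this accounts for all relations involving no marked cell.

The remaining relations belong to the four faces of the glued cells. A cell sharing a face with a marked cell has $o=-1$. So these relations say precisely that
$$\sigma_j=d_je_j\quad(j\ge1,\ d_j\ge1),\qquad \sigma_0=e_1+\dots+e_k .$$
Thus $H(\widehat S)$ is free abelian on $e_1,\dots,e_k$. Deleting a cell sets its generator equal to zero. Therefore $H(S)\cong\bigoplus_j\mathbb Z/d_j=C$.

This proves Proposition 2.2, and with it Theorem A. ∎

## 7. Proofs of the corollaries

*Proof of Corollary B.* Part (1) follows from Theorem A with $C$ finite.

For (2), take $C=\mathbb Z/6$. The group has elements of orders $2$ and $3$, whereas every torsion element of a residually $p$ group has $p$-power order.

For (3), recall from Section 5 that $\mathfrak h_3\cong C\oplus\mathbb Z^r$. Decomposability over a field $\Bbbk$ means that $\dim_\Bbbk\mathfrak h_3\otimes\Bbbk=r$, and decomposability means that this holds for every field. For finite $C$, it holds over $\mathbb Q$ and fails over $\mathbb F_p$ for each prime $p$ dividing $|C|$. ∎

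*Proof of Corollary C.* Take the affine arrangement $\mathcal A$ of Section 3 for a pattern with $H(S)\cong C$.

Let $d-\Omega$ be flat, where $\Omega=\sum A_H\,d\log f_H$ has matrices of size $N$. Since $d\Omega=0$, flatness means that $\Omega\wedge\Omega=0$. So $d-\theta\Omega$ is flat for every $\theta\in\mathbb C$. Its monodromy $M_\theta$ depends continuously on $\theta$, and $M_0$ is trivial.

If $z\in K$, then $z$ has finite order, so $\operatorname{tr}M_\theta(z)$ takes only finitely many values. It is therefore constantly equal to $N$. A matrix of finite order with trace $N$ is the identity, so $M_1(z)=1$. Thus $K$ acts trivially on every Aomoto-realizable local system, and on every subquotient of one.

Conversely, let $g\notin K$. If $g\notin[G,G]$, it is detected by a rank-one local system, and all of these are realizable. Otherwise, by Section 5.2, it has nontrivial image in some $F_u$. The map $G\to F_u$ is induced by projection from $P_u$ to a punctured projective line. A faithful irreducible representation of $F_u$ of rank two is the monodromy of a Fuchsian system, by the Bolibrukh–Kostov theorem [AB]. The pullback of that system is an Aomoto realization that detects $g$. So the common kernel is exactly $K\cong C$.

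Finally, choose $1\neq z\in K$. By (5.2), it survives in the finitely generated nilpotent group $G/\gamma_4G$. That group is residually finite, so $z$ survives in a finite nilpotent quotient. Some irreducible representation of this quotient is nontrivial on $z$, and it defines the required local system. ∎

## References

[AB] D. V. Anosov and A. A. Bolibruch, *The Riemann–Hilbert Problem*, Vieweg, 1994.

[AGV] E. Artal Bartolo, B. Guerville-Ballé and J. Viu-Sos, *Fundamental groups of real arrangements and torsion in the lower central series quotients*, Exp. Math. 29 (2020); arXiv:1704.04152.

[AH] S. Adachi and K. Hiroe, *Middle convolution for affine hyperplane arrangements and Aomoto realizability*, arXiv:2601.00544.

[Ao] K. Aomoto, *Fonctions hyperlogarithmiques et groupes de monodromie unipotents*, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 25 (1978).

[Be] D. Bessis, *Finite complex reflection arrangements are $K(\pi,1)$*, Ann. of Math. 181 (2015).

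[CF] D. C. Cohen and M. J. Falk, *On graphic arrangement groups*, arXiv:1908.07664.

[CFR] D. C. Cohen, M. J. Falk and R. C. Randell, *Discriminantal bundles, arrangement groups, and subdirect products of free groups*, arXiv:1008.0417.

[CS] D. C. Cohen and A. I. Suciu, *The braid monodromy of plane algebraic curves and hyperplane arrangements*, Comment. Math. Helv. 72 (1997).

[De] P. Deligne, *Les immeubles des groupes de tresses généralisés*, Invent. Math. 17 (1972).

[DS] G. Denham and A. I. Suciu, *Multinets, parallel connections, and Milnor fibrations of arrangements*, Proc. London Math. Soc. 108 (2014).

[FR1] M. Falk and R. Randell, *Pure braid groups and products of free groups*, Contemp. Math. 78 (1988).

[FR2] M. Falk and R. Randell, *On the homotopy theory of arrangements, II*, Adv. Stud. Pure Math. 27 (2000); arXiv:math/0002107, whose numbering we follow.

[Ha] R. Hain, *On a generalization of Hilbert's 21st problem*, Ann. Sci. École Norm. Sup. 19 (1986).

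[Ma] I. Marin, *Residual nilpotence for generalizations of pure braid groups*, arXiv:1111.5601.

[OT] P. Orlik and H. Terao, *Arrangements of Hyperplanes*, Springer, 1992.

[PoS] R. D. Porter and A. I. Suciu, *Homology, lower central series, and hyperplane arrangements*, arXiv:1906.04885.

[PS] S. Papadima and A. I. Suciu, *When does the associated graded Lie algebra of an arrangement group decompose?*, Comment. Math. Helv. 81 (2006); arXiv:math/0309324.

[Ra] R. Randell, *The fundamental group of the complement of a union of complex hyperplanes*, Invent. Math. 69 (1982); correction, Invent. Math. 80 (1985).

[Su] A. I. Suciu, *On the topology and combinatorics of decomposable arrangements*, arXiv:2404.04784.

[Yo] M. Yoshinaga, *Double coverings of arrangement complements and 2-torsion in Milnor fiber homology*, Eur. J. Math. 6 (2020).
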